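\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{alg}{Algorithm}
\newcommand{\qed}{\nopagebreak\hfill$\Box$}
\newenvironment{proof}{\par\noindent{\bf Proof}:}{\qed\par\medskip}
\newcommand{\myparagraph}[1]{\par\smallskip\par\noindent{\bf #1:~}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tF}{\tilde F}
\newcommand{\hU}{\hat U}
\newcommand{\cA}{\mathcal{A}}

\title{On Lagrangian Relaxation and Submodular Allocation Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
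We determine what can be gained, in constrained submodular maximization, from an oracle that solves the Lagrangian relaxation exactly for any multipliers (a {\em demand oracle}). For every class of matroid constraints closed under replication, the best ratio attainable with polynomially many queries is {\em equal} to the worst-case duality gap of the relaxation. Any constant improvement takes exponentially many queries.

In particular, for any number of players, the optimal demand-query ratio for the {\em submodular welfare} problem is the integrality gap of the configuration LP. For two players this lowers the upper bound on the ratio from $17/18$ to $5/6$. The technique also answers two questions of Badanidiyuru, Dobzinski and Oren: the optimal demand-query ratio is $1-1/e$ for a monotone function under a matroid constraint, and $1/2$ for a non-monotone function under a cardinality constraint. Finally, we show that a ratio of $0.782$ for submodular welfare requires exponential communication, whatever oracles are used. The previous bound was $1-\frac{1}{2e}\approx 0.816$.
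\end{abstract}

\section{Introduction}

Lagrangian relaxation replaces the constraints of a problem by prices. In this paper we ask how far one can get by solving the priced problem, repeatedly and adaptively. We are given a universe $U$, partitioned into {\em blocks} $U_1,\ldots,U_k$, a domain $X\subseteq 2^U$, and a submodular function $f_i:2^{U_i}\to\mathbb{R}_{\ge 0}$ with $f_i(\emptyset)=0$ for each block. The problem is
\begin{equation}
\Pi:\quad \max_{S\in X}\ f(S),\qquad\mbox{where } f(S)=\sum_{i=1}^k f_i(S\cap U_i).
\end{equation}
If $X$ is described by linear constraints and these are moved into the objective, the problem splits into the relaxations
\begin{equation}
\Pi_i(\lambda):\quad \max_{S\subseteq U_i}\ f_i(S)-\lambda(S),
\end{equation}
where $\lambda$ is a vector of multipliers and $\lambda(S)=\sum_{e\in S}\lambda_e$.

Kulik, Shachnai and Tamir \cite{KST15} studied subset selection with a budget. They turned an $r$-approximation for the relaxation into an $(\frac{r}{r+1}-\eps)$-approximation for the problem, and gave an example in which no combination of the returned solutions does better. Such an example limits one way of using the relaxation. An algorithm may also delete elements, force elements, or choose multipliers unrelated to the constraints, and thereby reach solutions that the natural relaxation misses. We show that for submodular objectives this freedom does not help in the worst case. Any instance with a duality gap can be turned into an instance whose optimum is close to the Lagrangian bound, but is invisible to the oracle.

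\subsection{Submodular Subset Selection Problems}

We apply our results to the following problems.

\myparagraph{Submodular Welfare (SW)}
There is a set $J$ of items and $k$ players, each with a monotone submodular valuation on $J$. The goal is to give the players disjoint bundles of maximum total value. Here $U_i=\{i\}\times J$, and $X$ is the partition matroid in which each item is used at most once. The multipliers are item prices.

\myparagraph{Matroid and Budget Constraints}
There is a single monotone function. The domain is a matroid, or is defined by $d$ budget constraints.

\myparagraph{Non-monotone Selection}
There is a single function, not necessarily monotone, and a cardinality constraint.

\subsubsection{Definitions and Notation}

An algorithm knows $X$ and accesses the functions by {\em queries}. A {\em value query} $(i,S)$ returns $f_i(S)$. A {\em Lagrangian query} $(i,\lambda)$, with $\lambda\in\mathbb{R}^{U_i}$, returns an optimal solution of $\Pi_i(\lambda)$. As in \cite{NS06,BDO12}, ties are broken by a fixed order on the subsets, which does not depend on $f_i$. Lagrangian queries with non-negative multipliers are known as {\em demand queries}. For a monotone function negative multipliers add no power, since one can raise them to zero and add their elements to the answer.

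Write $\OPT=\max_{S\in X}f(S)$, and let $\conv(X)$ be the convex hull of the indicator vectors of $X$. The best upper bound on $\OPT$ given by the relaxation is
\begin{equation}
\label{eq:dual}
\LP=\min_{\lambda\in\mathbb{R}^U}\Big\{\sum_{i=1}^k\max_{S\subseteq U_i}\big(f_i(S)-\lambda(S)\big)+\max_{I\in X}\lambda(I)\Big\}.
\end{equation}
By linear programming duality, $\LP$ is also the maximum of $\sum_i\E_{S\sim\mu_i}f_i(S)$ over distributions $\mu_i$ on $2^{U_i}$ whose vector of marginals lies in $\conv(X)$. For SW this is the {\em configuration LP}.

\begin{definition}
The {\em gap} of a class of instances is the infimum of $\OPT/\LP$ over its instances with $\LP>0$. The gap of SW with $k$ players is denoted $\gamma_k$.
\end{definition}

The {\em multilinear extension} $F(z)$ of $f$ is the expected value of $f$ on a random set that contains each $e$ independently with probability $z_e$. Its second partial derivatives are non-positive. If $f$ is monotone, its first partial derivatives are non-negative. Ratios of randomized algorithms are measured in expectation.

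\subsection{Main Results}

Our main tool (Theorem \ref{thm:hide}) converts any gap between $\LP$ and the multilinear extension into an exponential lower bound on the number of Lagrangian queries. We complement it (in Theorem \ref{thm:alg}) by an algorithm that attains the gap with polynomially many queries. The two bounds coincide for every class of matroids closed under replication (Theorem \ref{thm:main}).

For SW this gives the following (Section \ref{sec:sw}). {\em For every $k$, polynomially many demand queries suffice for the ratio $\gamma_k$, and for every $\eps>0$ the ratio $\gamma_k+\eps$ requires exponentially many.} Thus no use of demand queries improves on the configuration LP, and every gap instance is also a lower bound. For example, with two players no ratio above $5/6$ is possible.

Under a matroid constraint, the optimal ratio for a monotone function is $1-1/e$, the same as with value queries alone. The same is true in the limit of many budget constraints (Section \ref{sec:matroid}). For a non-monotone function under a cardinality constraint the optimal ratio is $1/2$ (Section \ref{sec:nonmon}). This is the ratio $\frac{r}{r+1}$ of \cite{KST15} at $r=1$.

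In Section \ref{sec:comm} we allow the players of SW to exchange arbitrary messages. We show that the ratio $0.782$ requires exponential communication when $k$ is a large constant.

Two limitations should be noted. We identify the optimal ratio for SW with $\gamma_k$, but do not compute $\gamma_k$. Also, the algorithm of Theorem \ref{thm:alg} is efficient in queries and not in running time. The lower bounds hold regardless of running time.

\subsection{Related Work}

The configuration LP can be solved with polynomially many demand queries \cite{NS06,BN09}. Dobzinski and Schapira \cite{DS06} rounded it to obtain the ratio $1-1/e$ for SW. Feige and Vondr\'ak \cite{FV10} improved this to $1-1/e+\eps_0$ for a small constant $\eps_0>0$, and to $13/17$ for two players. They also gave instances with gap $5/6$ for two players and about $0.782$ for many players. These instances limit only algorithms that are analyzed against the LP. With value queries alone, $1-1/e$ is optimal \cite{V08,MSV08}.

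To the best of our knowledge, the strongest lower bounds for SW with demand queries were the communication bounds of Dobzinski and Vondr\'ak \cite{DV13}: $17/18$ for two players and $1-\frac1{2e}$ for many. Section \ref{sec:comm} follows their plan of reducing set disjointness to functions with many ``peaks''. Their functions let a set be close to only one peak. Ours allow several, and this is what makes the constant of the Feige--Vondr\'ak instance reachable.

Badanidiyuru, Dobzinski and Oren \cite{BDO12} studied budgeted maximization with demand queries. They obtained the ratio $1/2$ for subadditive functions under a cardinality constraint and proved it optimal for fractionally subadditive functions. For submodular functions they gave algorithms and matching gaps, and ruled out an FPTAS. They left open, among other cases, the optimal ratios for non-monotone submodular functions and for matroid constraints. A demand-query lower bound for budgeted contracts appears in \cite{FGPS25}. Doron-Arad and Shachnai \cite{DS23} showed, under the Small Set Expansion Hypothesis, that $1/2$ is optimal for budgeted independent set in bipartite graphs.

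We borrow two ideas. Making a function exactly symmetric near symmetric points, by a slowly varying cutoff and a concave correction, comes from the value-query lower bounds of \cite{FMV11,MSV08} and Vondr\'ak's symmetry gap \cite{V13}. The rounding in Section \ref{sec:alg} is the oblivious rounding of Feige, Feldman and Talgam-Cohen \cite{FFT16}. The new step in Section \ref{sec:hide} is to hide the solution in an {\em average of independent copies} of the instance. All copies face nearly the same prices, so a Lagrangian query gains almost nothing by treating them differently, and a tiny penalty stops it from doing so.

\section{Hiding a Solution from the Lagrangian Relaxation}
\label{sec:hide}

Fix functions $f_1,\ldots,f_k$ on the blocks of $U$. Fix also two lists $(S_a)_{a\in\Z_K}$ and $(I_b)_{b\in\Z_K}$ of subsets of $U$, such that {\em every element appears in the two lists equally often}. In the applications, the sets $S_a$ have high average value and the sets $I_b$ describe a feasible solution.

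For an integer $m$, let $\hU=U\times[m]\times\Z_K$, with blocks $\hU_i=U_i\times[m]\times\Z_K$. We call $(e,j,s)$ a {\em copy} of $e$ in {\em group} $j$. For $T\subseteq\hU$, let $z_e(T)$ be the fraction of the $mK$ copies of $e$ that belong to $T$. For $c\in\Z_K^m$, let
\[
T_c=\{(e,j,s):\ e\in I_{s+c_j}\}.
\]

\begin{theorem}
\label{thm:hide}
For every $\eps>0$ there is $\delta>0$ such that, for all large $m$, there are objectives $g=\sum_i g_i$ and $h^c=\sum_i h^c_i$ ($c\in\Z_K^m$) on the blocks of $\hU$ with the following properties. All the functions $g_i,h^c_i$ are non-negative, submodular, zero on $\emptyset$, and bounded independently of $m$. They are monotone if the $f_i$ are. Moreover,
\begin{enumerate}
\item $g(T)\le F(z(T))+\eps$ for every $T\subseteq\hU$.
\item $h^c(T_c)\ge\frac1K\sum_a f(S_a)-\eps$ for every $c$.
\item For every fixed query and a uniformly random $c$, the answers for $g$ and $h^c$ differ with probability at most $2^{-\delta m}$.
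\end{enumerate}
\end{theorem}

Each query concerns one block, so we can treat the blocks separately, with error $\eps/k$ and the same $c$. Hence we assume that $k=1$. By scaling, assume that $0\le f\le1$. Let $n=|U|$.

\subsection{The Functions}

For each $e$, choose a permutation $\pi_e$ of $\Z_K$ such that $e\in I_b$ if and only if $e\in S_{\pi_e(b)}$. Give the copy $(e,j,s)$ the {\em label} $\pi_e(s+c_j)$. Let $Q_{e,a}$ be the set of copies of $e$ with label $a$. It has one copy in each group, and for a random $c$ these $m$ copies are uniform in their groups and independent. Put
\[
y_{e,a}(T)=|T\cap Q_{e,a}|/m .
\]
We regard $y$ as a point of the cube $[0,1]^{U\times\Z_K}$. Write $y_a=(y_{e,a})_{e\in U}$ and $z=\frac1K\sum_a y_a$; this agrees with the definition of $z(T)$. Note that $y_a(T_c)$ is the indicator vector of $S_a$.

Let $\beta\in(0,1)$ be a small constant. With $\sigma(z)=\sum_e z_e$, define
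\[
\tF(z)=F(z)+\beta\Big((n+1)\sigma(z)-\tfrac12\sigma(z)^2\Big).
\]
All second partial derivatives of $\tF$, including the pure ones, are at most $-\beta$. If $f$ is monotone, all first partial derivatives are at least $\beta$. Also, $F+\beta\sigma\le\tF\le F+\beta(n+1)^2$. Let
\[
G(y)=\tF(z),\qquad H(y)=\frac1K\sum_a\tF(y_a),\qquad \Delta=H-G,\qquad D(y)=\frac1K\sum_a\|y_a-z\|_2^2 .
\]
Then $D\le\frac1K\sum_{e,a}y_{e,a}^2\le\sigma(z)\le n$. Below, $\partial$ and $\partial'$ denote derivatives with respect to any two coordinates of $y$, possibly equal. There is a constant $C\ge1$, depending only on $n$ and $K$, such that throughout the cube
\begin{equation}
\label{eq:taylor}
|\Delta|\le CD,\qquad|\partial\Delta|\le C\sqrt D,\qquad|\partial D|\le C\sqrt D,\qquad|\partial\partial' D|\le C.
\end{equation}
For the first bound, expand each $\tF(y_a)$ around $z$; the linear terms sum to zero. The others follow from
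\[
\frac{\partial\Delta}{\partial y_{e,a}}=\frac1K\Big(\frac{\partial\tF}{\partial z_e}(y_a)-\frac{\partial\tF}{\partial z_e}(z)\Big),\qquad
\frac{\partial D}{\partial y_{e,a}}=\frac2K(y_{e,a}-z_e).
\]
We fix $\beta$ so that $\beta(n+1)^2\le\eps$ and $\beta(Cn+1)\le\eps$.

Next, for any $\alpha>0$ there are $\tau\in(0,\beta)$ and a twice continuously differentiable $\chi:[0,\infty)\to[0,1-\beta]$ such that
\begin{equation}
\label{eq:cutoff}
\chi=0\mbox{ on }[0,\tau],\qquad\chi=1-\beta\mbox{ on }[\beta,\infty),\qquad|t\chi'(t)|\le\alpha,\qquad|t^2\chi''(t)|\le\alpha .
\end{equation}
Indeed, fix a non-decreasing $C^2$ piecewise polynomial $\xi$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Take $\tau=\beta2^{-N}$ and $\chi(t)=\frac{1-\beta}{N}\sum_{i=0}^{N-1}\xi(t/(2^i\tau))$. At each $t$ at most one term has non-zero derivatives, so the last two quantities in \eqref{eq:cutoff} are $O(1/N)$.

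Let $\eta=\beta\tau$. Abbreviating $\chi=\chi(D(y))$, we define
\begin{equation}
\label{eq:psi}
\Psi=G+\chi\cdot(\Delta-\eta)=(1-\chi)\,G+\chi\cdot(H-\eta),
\end{equation}
and set $g(T)=\tF(z(T))$ and $h^c(T)=\Psi(y(T))$. The function $g$ does not depend on $c$. The constant $\eta$ is the penalty for treating the labels differently.

\begin{lemma}
If $\alpha$ is small enough, then $g$ and $h^c$ are non-negative, submodular, and zero on $\emptyset$. They are monotone if $f$ is, and they satisfy Properties 1 and 2.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:psi} gives
\begin{align*}
\partial\Psi&=(1-\chi)\,\partial G+\chi\,\partial H+\big[\chi'\,\partial D\,(\Delta-\eta)\big],\\
\partial\partial'\Psi&=(1-\chi)\,\partial\partial'G+\chi\,\partial\partial'H\\
&\qquad+\big[\chi'(\partial D\,\partial'\Delta+\partial'D\,\partial\Delta)+(\chi''\,\partial D\,\partial'D+\chi'\,\partial\partial'D)(\Delta-\eta)\big].
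\end{align*}
The bracketed terms vanish unless $D\ge\tau$, and then $|\Delta-\eta|\le(C+1)D$. By \eqref{eq:taylor}, \eqref{eq:cutoff} and $D\le n$, each bracket has absolute value at most $C'\alpha$, where $C'$ depends only on $n$ and $K$. Take $\alpha=\beta^2/(K^2C')$.

We have $\partial\partial'G\le-\beta/K^2$, $\partial\partial'H\le0$ and $1-\chi\ge\beta$. Hence $\partial\partial'\Psi\le0$. If $f$ is monotone, then $\partial G,\partial H\ge\beta/K$, and so $\partial\Psi\ge0$. Adding an element to $T$ increases one coordinate of $y$ by $1/m$. Therefore $g$ and $h^c$ are submodular, and monotone if $f$ is.

Both functions vanish on $\emptyset$. Also $G,H\ge\beta\sigma(z)\ge\beta D$. If $\chi>0$ then $D>\tau$, so $H\ge\eta$. Thus $\Psi\ge0$.

Property 1 follows from the choice of $\beta$. For Property 2, write $\Psi=H-(1-\chi)\Delta-\chi\eta$. If $D\ge\beta$ then $(1-\chi)|\Delta|\le\beta Cn$, and otherwise $|\Delta|\le\beta C$. Hence $\Psi\ge H-\eps$ everywhere. Finally, $H(y(T_c))\ge\frac1K\sum_af(S_a)$.
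\end{proof}

All the constants above are independent of $m$. If $f$ is rational, they can be chosen so that the values of $g$ and $h^c$ are rationals with $O(\log m)$ bits.

\subsection{Answering the Queries}

It remains to prove Property 3. An event holds {\em with high probability} if it fails with probability $2^{-\Omega(m)}$ over $c$, uniformly in the query.

\begin{lemma}
\label{lem:value}
For any fixed $T$, with high probability $D(y(T))\le\tau$, and hence $h^c(T)=g(T)$.
\end{lemma}
\begin{proof}
Each $y_{e,a}(T)$ is an average of $m$ independent indicators and has mean $z_e(T)$. By Hoeffding's inequality, with high probability all $nK$ deviations are at most $\sqrt{\tau/n}$.
\end{proof}

Now fix a Lagrangian query $\lambda\in\mathbb{R}^{\hU}$. Let $B$ bound $|\partial G|$ and $|\partial\Psi|$ on the cube. Adding one element changes $g$ or $h^c$ by at most $B/m$. So, for both functions, an element with multiplier above $B/m$ is in no optimal solution, and one with multiplier below $-B/m$ is in all of them. Truncating the multipliers to $[-2B/m,2B/m]$ therefore leaves the optimal solutions unchanged, and we assume that this has been done. Let
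\[
V=\max_T\ \big(g(T)-\lambda(T)\big).
\]
The next lemma is the key step. It says that knowing the labels is nearly useless against fixed prices.

\begin{lemma}
\label{lem:prices}
With high probability, $H(y(T))-\lambda(T)\le V+\eta/2$ for all $T\subseteq\hU$ simultaneously.
\end{lemma}
\begin{proof}
For real $t$, let
\[
\phi_e(t)=\sum_{x\ \mathrm{a\ copy\ of}\ e}(t-\lambda_x)^+,\qquad\phi_{e,a}(t)=\sum_{x\in Q_{e,a}}(t-\lambda_x)^+ .
\]
If $t$ is one of the multipliers, then $\phi_{e,a}(t)$ is a sum of $m$ independent terms in $[0,4B/m]$, with mean $\phi_e(t)/K$. By Hoeffding's inequality and a union bound over $O(m)$ events, with high probability
\begin{equation}
\label{eq:conc}
\phi_{e,a}(t)\le\frac{\phi_e(t)}K+\frac{\eta}{2nK}\qquad\mbox{for all $e$, $a$ and all multipliers $t$.}
\end{equation}
Assume \eqref{eq:conc} and take any $T$. For each label $a$, form a set $T^a$ by taking, for every $e$, the $K|T\cap Q_{e,a}|$ copies of $e$ with the smallest multipliers, regardless of their labels. Then $z(T^a)=y_a(T)$, and so
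\begin{equation}
\label{eq:avg}
H(y(T))=\frac1K\sum_ag(T^a).
\end{equation}
Let $r=|T\cap Q_{e,a}|$, and let $p_{e,a}$ be the sum of the multipliers of the $Kr$ copies of $e$ in $T^a$. If $r\geq1$ and $t$ is the largest of these multipliers, then $p_{e,a}=Krt-\phi_e(t)$. Hence
\[
\lambda(T\cap Q_{e,a})\ \ge\ rt-\phi_{e,a}(t)\ \ge\ \frac{p_{e,a}}K-\frac{\eta}{2nK}.
\]
The resulting inequality is trivial if $r=0$. Summing over $e$ and $a$, we get $\lambda(T)\ge\frac1K\sum_a\lambda(T^a)-\eta/2$. Together with \eqref{eq:avg},
\[
H(y(T))-\lambda(T)\le\frac1K\sum_a\big(g(T^a)-\lambda(T^a)\big)+\frac\eta2\le V+\frac\eta2 .
\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:hide}:}
Value queries are covered by Lemma \ref{lem:value}. For the query $\lambda$, let $T^*$ be the answer for $g$; it does not depend on $c$. With high probability, Lemma \ref{lem:prices} holds and $h^c(T^*)=g(T^*)$. Then, by \eqref{eq:psi}, every $T$ satisfies
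\[
h^c(T)-\lambda(T)\le(1-\chi)V+\chi\cdot(V-\eta/2)=V-\chi\eta/2,
\]
where $\chi=\chi(D(y(T)))$. So the optimal value for $h^c$ is $V$, and $T^*$ attains it. Every optimal $T$ for $h^c$ has $\chi=0$, and is thus optimal for $g$. Since $T^*$ is the first optimal set for $g$ in the tie-breaking order, it is also the first for $h^c$.
\qed

\subsection{The Lower Bound}

\begin{corollary}
\label{cor:lb}
Let $P\subseteq[0,1]^U$ be a polytope. For each $m$, let $\hat X\subseteq2^{\hU}$ be a domain that contains every $T_c$ and satisfies $z(T)\in P$ for all $T\in\hat X$. Assume that $\sum_af(S_a)>0$. Then, for any constant
\[
\rho>\frac{\max_{z\in P}F(z)}{\frac1K\sum_af(S_a)},
\]
every randomized $\rho$-approximation algorithm for submodular maximization over $\hat X$ makes $2^{\Omega(|\hU|)}$ queries. If the $f_i$ are monotone, this holds already for monotone instances.
\end{corollary}
\begin{proof}
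Apply Theorem \ref{thm:hide} with a small $\eps$, and consider an algorithm that makes at most $2^{\delta m/2}$ queries. Fix its coins and run it on $g$. This determines a sequence of queries and an output $T\in\hat X$, none of which depends on $c$. Append the $k$ value queries that evaluate $T$. By Property 3, with probability $1-o(1)$ all these queries have the same answers for $h^c$. In that case the algorithm also outputs $T$ on $h^c$, and $h^c(T)=g(T)\le\max_PF+\eps$.

The functions are bounded. Averaging over the coins, there is a $c$ for which the expected value of the output on $h^c$ is at most $\max_PF+\eps+o(1)$. By Property 2, the optimum for $h^c$ is at least $\frac1K\sum_af(S_a)-\eps$. For small $\eps$ and large $m$ the ratio is below $\rho$. Finally, $|\hU|=\Theta(m)$.
\end{proof}

\section{An Approximation Algorithm that Attains the Gap}
\label{sec:alg}

Fix a domain $X$ and its blocks. Let $\mathcal F$ be either the set of all objectives $(f_1,\ldots,f_k)$ or the set of monotone ones, and let $\gamma(X)$ be the gap over $\mathcal F$. In both cases $\mathcal F$ is a convex polyhedral cone. We assume that the values of the input functions are rationals with a known bound on their encoding length.

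\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
\begin{alg} Rounding the Lagrangian bound
\label{alg:round}
\begin{enumerate}
\item Find distributions $\mu_1,\ldots,\mu_k$ that attain $\LP$, and query the values of the sets in their supports.
\item Let $\mathcal C$ consist of all $f'\in\mathcal F$ that have these values on these sets. Find a distribution $\nu$ on $X$ that maximizes $\min_{f'\in\mathcal C}\E_{S\sim\nu}f'(S)$.
\item Return a sample from $\nu$.
\end{enumerate}
\end{alg}
\end{minipage}}
\end{center}

\begin{theorem}
\label{thm:alg}
Algorithm \ref{alg:round} returns a solution of expected value at least $\gamma(X)\cdot\LP\ge\gamma(X)\cdot\OPT$. The number of queries is polynomial in $|U|$ and in the encoding length of the values.
\end{theorem}
\begin{proof}
Write \eqref{eq:dual} as the problem of minimizing $u_0+\sum_{i\geq1}u_i$, subject to $u_i+\lambda(S)\ge f_i(S)$ for all $i\ge1$ and $S\subseteq U_i$, and $u_0\ge\lambda(I)$ for all $I\in X$. The first family of constraints is separated by one Lagrangian query and one value query per block. The second requires no queries. The ellipsoid method solves this program with polynomially many separation calls, and yields an optimal dual solution supported on the constraints that were returned \cite{GLS88}. This gives the $\mu_i$. Steps 2 and 3 make no queries.

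For every $f'\in\mathcal C$, the distributions $\mu_i$ are feasible and have value $\LP$. Hence $\max_{S\in X}f'(S)\ge\gamma(X)\LP$. So the convex set $\{(f'(S))_{S\in X}:f'\in\mathcal C\}$ is disjoint from the open orthant of vectors whose coordinates are all below $\gamma(X)\LP$. A separating hyperplane has a non-negative normal. Scaled to sum to $1$, this normal is a distribution $\nu$ with $\E_\nu f'\ge\gamma(X)\LP$ for all $f'\in\mathcal C$. The input $f$ belongs to $\mathcal C$.
\end{proof}

The $t$-fold {\em replication} of $X$ is the domain on $U\times[t]$, with blocks $U_i\times[t]$, that consists of the sets $T$ with $\{e:(e,j)\in T\}\in X$ for all $j$. For a matroid, this is the direct sum of $t$ copies.

\begin{theorem}
\label{thm:main}
Let $\mathcal D$ be a class of matroid domains, with blocks, that is closed under replication. Let $\gamma$ be the gap over $\mathcal D$, either for all objectives or for the monotone ones. For these objectives, the ratio $\gamma$ is attainable with polynomially many queries. For every $\eps>0$, the ratio $\gamma+\eps$ requires a number of queries exponential in the size of the universe.
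\end{theorem}
\begin{proof}
The first claim is Theorem \ref{thm:alg}. For the second, take $X\in\mathcal D$ and $f$ with $\OPT/\LP<\gamma+\eps$. We may assume that $f$ is rational, since rational points are dense in $\mathcal F$.

The value $\LP$ is attained by distributions $\mu_i$ together with a distribution on $X$ that has the same marginals. These form a point of a rational polytope, so we may take all the probabilities to be multiples of some $1/K$. Write each $\mu_i$ as a list of $K$ sets, and let $S_a$ be the union of the $a$-th sets of these lists. Write the distribution on $X$ as a list $(I_b)$. Every element appears in the two lists equally often, and $\frac1K\sum_af(S_a)=\LP$.

Let $\hat X$ be the $mK$-fold replication of $X$, and let $P=\conv(X)$. Then $T_c\in\hat X$. For $T\in\hat X$, the vector $z(T)$ is an average of $mK$ members of $X$, so it lies in $P$. By pipage rounding \cite{CCPV11,V13}, for a matroid and any submodular function, every $z\in P$ can be rounded to an independent set of value at least $F(z)$. Hence $\max_PF=\OPT$, and Corollary \ref{cor:lb} applies.
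\end{proof}

\section{Applications to Submodular Subset Selection}

\subsection{Submodular Welfare}
\label{sec:sw}

Replicating an instance of SW copies the items and keeps the players. Each block is still the valuation of one player, so the queries are exactly the players' value and demand queries. Theorem \ref{thm:main} gives the next result.

\begin{theorem}
\label{thm:sw}
For every $k$, polynomially many demand and value queries suffice for a $\gamma_k$-approximation for SW with $k$ players. For every $\eps>0$, any randomized $(\gamma_k+\eps)$-approximation makes $2^{\Omega(|J|)}$ queries. The same holds, with $\inf_k\gamma_k$, when $k$ is part of the input.
\end{theorem}

\begin{corollary}
For SW with two players, any constant ratio above $5/6$ requires exponentially many demand queries.
\end{corollary}
\begin{proof}
We recall the instance of \cite{FV10}, with items $1,2,3,4$. For both players, single items are worth $1$, sets of three or more items are worth $2$, and the pairs $\{1,4\},\{2,3\}$ are worth $5/3$. The first player values $\{1,2\},\{3,4\}$ at $2$ and $\{1,3\},\{2,4\}$ at $4/3$. For the second player these two values are exchanged.

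Any two pairs that share an item have total value at least $3$, from which submodularity follows. Every allocation has value at most $10/3$. If each player takes each of her two best pairs with probability $1/2$, we get $\LP=4$. Thus $\gamma_2\le5/6$.
\end{proof}

\subsection{Matroid and Budget Constraints}
\label{sec:matroid}

\begin{theorem}
For a monotone submodular function under $d$ cardinality constraints on disjoint sets, any constant ratio above $1-(1-1/d)^d$ requires exponentially many queries.
\end{theorem}
\begin{proof}
Let $U=\Z_d$, $K=d$, $f(S)=\min\{1,|S|\}$ and $S_a=I_a=\{a\}$. Let $\hat X$ allow at most $m$ of the $md$ copies of each element, and let $P=[0,1/d]^U$. Then $T_c\in\hat X$ and $\frac1K\sum_af(S_a)=1$, while $F\le1-(1-1/d)^d$ on $P$. Apply Corollary \ref{cor:lb}.
\end{proof}

These constraints form a partition matroid. Value queries suffice for the ratio $1-1/e$ under any matroid \cite{CCPV11}, and for $1-1/e-\eps$ under any fixed number of budgets \cite{KST13}. Letting $d$ grow, we see that $1-1/e$ is the optimal ratio for matroids even with demand queries, and is the limit of the optimal ratios for $d$ budgets.

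\subsection{Non-monotone Functions}
\label{sec:nonmon}

\begin{theorem}
For a non-negative submodular function under a cardinality constraint, the ratio $1/2$ is attainable with polynomially many queries. Any constant ratio above $1/2$ requires exponentially many.
\end{theorem}
\begin{proof}
A non-negative submodular function is subadditive. Hence the algorithm of \cite[Theorem 5.1]{BDO12}, which achieves $1/2$ for (not necessarily monotone) subadditive functions with polynomially many demand queries, applies.

For the lower bound, let $U=\{0,1,\ldots,K^2\}$. Let $f$ be the directed cut function with arcs $(0,i)$ of weight $1/K^2$ and arcs $(i,0)$ of weight $1/K$, for all $i\ge1$. Use the same list for $(S_a)$ and $(I_b)$: one set is $U\setminus\{0\}$, and the other $K-1$ sets are $\{0\}$. The average value is $2-1/K$, and the average size is below $K+1$.

Let $\hat X$ consist of the sets of size at most $(K+1)mK$, and let $P=\{z:\sum_ez_e\le K+1\}$. For $z\in P$, the average $t$ of $z_1,\ldots,z_{K^2}$ is at most $(K+1)/K^2$. Hence
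\[
F(z)=z_0(1-t)+Kt(1-z_0)\le1+1/K.
\]
Apply Corollary \ref{cor:lb} with $K$ large.
\end{proof}

\section{Submodular Welfare with General Communication}
\label{sec:comm}

We now let each player know her own valuation and write arbitrary messages on a common board.

\begin{theorem}
\label{thm:comm}
There is a constant $k$ such that every randomized protocol with ratio $0.782$ for SW with $k$ players uses $2^{\Omega(|J|)}$ bits of communication.
\end{theorem}

Throughout this section, $\delta=10^{-6}$, $L=1/\delta$ and $R=4(L+2)/\delta$. The constant $k$ is sufficiently large in terms of these, and there are $kq$ items, with $q\to\infty$.

\subsection{Valuations with Many Peaks}

\begin{lemma}
\label{lem:peaks}
Let $\cA$ be a family of sets of $q$ items, any two of which share at most $2q/k$ items. There is a monotone submodular $f:2^J\to[0,1]$ with $f(\emptyset)=0$ such that
\begin{enumerate}
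\item $f(A)\ge1-\delta$ for all $A\in\cA$.
\item For every $T$ there are a subfamily $\cA'\subseteq\cA$ of size below $R$ and pairwise disjoint sets $T_A\subseteq T\cap A$ ($A\in\cA'$) such that, with $t_A=|T_A|/q$ and $a_0=(1+\delta)|T|/q-\sum_At_A$,
\[
f(T)\le1-e^{-a_0}\prod_{A\in\cA'}(1-t_A).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in[0,1]^J$, let $u$, $z_A$ and $o_{AA'}$ be $1/q$ times the sum of the coordinates of $x$ over $J$, $A$ and $A\cap A'$, respectively. We identify sets with their indicator vectors, and work in the region $u\le L+1$. In this region fewer than $R$ sets have $z_A>\delta/2$. Otherwise, $R$ such sets would give $u\ge R\delta/2-R^2/k>L+1$.

Let $\varphi(z)=0$ for $z\le\delta$, and $\varphi(z)=-\ln(1-z+\delta)-(z-\delta)$ for $z>\delta$. The derivative $\varphi'$ is non-negative and Lipschitz, and $\varphi''=(1+\varphi')^2$ for $z>\delta$. Fix a $C^2$ function $\zeta:[0,1]\to[0,1]$ that is $0$ on $[0,\delta/2]$ and $1$ on $[\delta,1]$. Define
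\[
\Omega=\frac12\sum_{\{A,A'\}}\zeta(z_A)\zeta(z_{A'})\,o_{AA'}^2,\qquad W=(1+\delta)u+\sum_{A\in\cA}\varphi(z_A)-\Omega,
\]
where the first sum is over pairs of distinct sets. The term $\Omega$ restores submodularity for items that lie together in several peaks.

Write $\partial_i=q\,\partial/\partial x_i$. At most $R^2$ pairs contribute to $\Omega$ or its derivatives, and $o_{AA'}\le2/k$. In $\Omega$ and its first two derivatives, every term has a factor $o_{AA'}$, except those in which $o_{AA'}^2$ is differentiated twice. Hence, for large $k$,
\[
0\le\Omega\le\frac\delta2,\qquad|\partial_i\Omega|\le\frac\delta2,\qquad
\partial_i\partial_j\Omega\ge\sum_{\{A,A'\}:\ i,j\in A\cap A'}\zeta(z_A)\zeta(z_{A'})-\frac\delta2 .
\]
Fix $i$ and $j$. Suppose that $r$ sets with $z_A>\delta$ contain both, and let $w$ be the sum of $\varphi'(z_A)$ over these sets. Then $\partial_iW,\partial_jW\ge1+w+\delta/2$. The sum of $(1+\varphi'(z_A))^2$ over these sets is at most $(1+w)^2+r-1$, and $r-1\le\binom r2$. Therefore
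\[
\partial_i\partial_jW\le(1+w)^2+r-1-\binom r2+\frac\delta2\le\partial_iW\cdot\partial_jW .
\]
On any segment in direction $j$ this holds at all but finitely many points. So $1-e^{-W}$ is increasing in the region, and its partial derivatives are non-increasing. Since $W(0)=0$ and $\partial_iW\ge1$, we also have $W\ge u$.

Set $f(T)=1-e^{-\min\{W(T),L\}}$ if $u(T)\le L+1$, and $f(T)=1-e^{-L}$ otherwise. Consider the four sets obtained by adding a subset of $\{i,j\}$ to $T$. If $u(T)\ge L$, they all have the value $1-e^{-L}$. Otherwise they all lie in the region, where $f$ is the minimum of a constant and a monotone submodular function. Thus $f$ is monotone and submodular.

For $A\in\cA$ we have $W(A)\ge1+\varphi(1)-\delta/2\ge\ln(1/\delta)$, which gives the first claim. For the second, we may assume that $u(T)\le L+1$, since a larger set has a subset in the region with the same value. Let $\cA'$ consist of the sets with $z_A>\delta$. Let $T_A$ consist of the items of $T\cap A$ that lie in no other member of $\cA'$. Then $t_A\ge z_A-2R/k\ge z_A-\delta$, so $\varphi(z_A)\le-\ln(1-t_A)-t_A$. Hence $W(T)\le a_0-\sum_A\ln(1-t_A)$.
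\end{proof}

\subsection{Proof of Theorem \ref{thm:comm}}

Let $J=[q]\times\Z_k$, and index the players by $\Z_k$. For each $r\in[N]$, choose $c^r\in\Z_k^q$ uniformly and independently, and let $A^r_p=\{(j,p+c^r_j):j\in[q]\}$. For a fixed $r$, the sets $A^r_p$ partition $J$. We require that sets with {\em distinct} indices $r$ satisfy the following.
\begin{enumerate}
\item[(i)] Any two share at most $2q/k$ items.
\item[(ii)] For $\ell\le kR$, any $\ell$ of them cover at most $q\sum_{i=0}^{\ell-1}e^{-i/k}$ items.
\end{enumerate}
The expectations are $q/k$ and $q\sum_{i=0}^{\ell-1}(1-1/k)^i$, and (ii) is trivial for $\ell=1$. By Hoeffding's inequality, each condition fails with probability $2^{-\Omega(q)}$. A union bound shows that all of them hold for some choice with $N=2^{\Omega(q)}$.

In the $k$-party disjointness problem, player $p$ holds $B_p\subseteq[N]$. The sets are either pairwise disjoint or have a common element. For constant $k$, deciding which case holds takes $\Omega(N)$ bits of randomized communication \cite{AMS99}. Let $f_p$ be given by Lemma \ref{lem:peaks} for the family $\{A^r_p:r\in B_p\}$. If there is a common element, then $(1-\delta)k\le\OPT\le k$.

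Now suppose that the sets $B_p$ are pairwise disjoint. Let $\kappa=\frac34-\frac14\ln4$. Let $\theta(a)=a/4$ for $0\le a\le\ln4$, and $\theta(a)=1-e^{-a}-\kappa$ for $a\ge\ln4$. The function $\theta$ is concave and vanishes at $0$, so it is subadditive. Also, $\theta(a)\le a/4$ and $1-e^{-a}\le\kappa+\theta(a)$. Define
\[
\psi(t)=\theta(-\ln(1-t))-\frac t4=
\begin{cases}-\frac14\ln(1-t)-\frac t4&0\le t\le\frac34,\\[2pt] \frac34t-\kappa&\frac34\le t\le1.\end{cases}
\]
This function is convex and non-decreasing, with values in $[0,1]$. Consider any allocation $(T_p)$. The second part of Lemma \ref{lem:peaks} gives
\begin{equation}
\label{eq:player}
f_p(T_p)\le\kappa+\frac{1+\delta}{4}\cdot\frac{|T_p|}q+\sum_{A\in\cA'_p}\psi(t_A).
\end{equation}
Over all the players there are at most $kR$ sets $T_A$. They are pairwise disjoint, and they lie in sets with distinct indices. By (ii), the sum of any $\ell$ of the numbers $t_A$ is at most $\sum_{i=0}^{\ell-1}e^{-i/k}$. That is, they are weakly majorized by the sequence $(e^{-i/k})_{i\ge0}$. Weak majorization is preserved by sums of a convex non-decreasing function \cite{MOA11}, so
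\[
\sum_p\sum_{A\in\cA'_p}\psi(t_A)\le\sum_{i\ge0}\psi(e^{-i/k})\le1+k\int_0^1\frac{\psi(t)}t\,dt .
\]
Summing \eqref{eq:player} and using $\sum_p|T_p|\le kq$, the welfare is at most $(\rho^*+\delta/4)k+1$, where
\[
\rho^*=\kappa+\frac14+\int_0^1\frac{\psi(t)}{t}\,dt=\kappa\Big(1-\ln\frac43\Big)+\frac14+\frac14\sum_{i\ge1}\frac{(3/4)^i}{i^2}=0.781985\ldots
\]
For large $k$ this bound is below $0.78199\,k$.

When there is a common element, a protocol with ratio $0.782$ has expected welfare at least $0.781999\,k$. As the welfare never exceeds $k$, it is above $0.781995\,k$ with constant probability. The players can therefore solve disjointness by running the protocol a constant number of times and announcing their values to constant precision. Hence the protocol uses $\Omega(N)=2^{\Omega(|J|)}$ bits.
\qed

\end{document}
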